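# Hadwiger's theorem for bounded valuations on fans and polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rotation-invariant real valuation on polyhedral cones that is bounded on one side is a linear combination of the conic intrinsic volumes. No continuity, measurability or monotonicity is assumed. This determines exactly when the formula of Backman, Manecke and Sanyal for hyperplane arrangements extends to all fans. We also classify the locally bounded invariant valuations on Euclidean, spherical and hyperbolic polytopes, and the nonnegative ones on Euclidean and spherical polytopes. This settles the locally bounded and nonnegative cases of a 1983 problem of McMullen and Schneider.

## 1. Introduction

Let $v_0,\dots,v_d$ be the conic intrinsic volumes in $\mathbb R^d$. For a fan $\mathcal N$ in the sense of [BMS], put $v_k(\mathcal N)=\sum_{C\in\mathcal N}v_k(C)$. If $\mathcal N$ is the fan of a hyperplane arrangement, these are its Whitney numbers [KS]. The main theorem of Backman, Manecke and Sanyal [BMS, Theorem 1.1] thus says that every rotation-invariant fan valuation satisfies
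$$\varphi(\mathcal N)=g_0v_0(\mathcal N)+\dots+g_dv_d(\mathcal N)\tag{$*$}$$
for suitable constants $g_k$ and all *arrangement* fans. They offered this as evidence for McMullen's conjectured spherical analogue of Hadwiger's theorem [H].

### Previous results

Invariant valuations are now known to be linear combinations of intrinsic volumes under each of the following hypotheses.

* **Continuity.** This is due to Knoerr [K2] and, independently, Wang and Wu [WW] on the sphere, and to Knoerr [K3] in hyperbolic space. Lotz [L2] gave a spherical proof whose vanishing step needs only integrability on orthoschemes.
* **Monotonicity.** This is due to Lotz [L1] for cones, and to Fu [F] in spherical and hyperbolic space.
* **Borel measurability**, for Euclidean polytopes. This is due to Knoerr [K1].

Earlier, Schneider [S, Theorem 6.2] treated spherical valuations that are both nonnegative and simple. Such valuations are monotone.

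McMullen and Schneider [MS, Problem 15.4] asked whether local boundedness or nonnegativity suffices on Euclidean polytopes. Both cases are recorded as open in [K1].

### New results

**Theorem A.** *Let $d\ge2$. An $SO(d)$-invariant real valuation on the polyhedral cones in $\mathbb R^d$ that is bounded below or bounded above is a linear combination of $v_0,\dots,v_d$.*

*Consequently, a rotation-invariant real fan valuation $\varphi$ has the form $(*)$ on **all** fans if and only if its values $\varphi(\{C\})$ on single cones are bounded on one side.*

Some condition is necessary, as one sees by composing $v_d$ with a discontinuous additive function.

Now let $X^n$ be $\mathbb R^n$, $\mathbb S^n$ or $\mathbb H^n$, with $n\geq1$. A polytope is the convex hull of a finite set; on the sphere it must lie in an open hemisphere. Its intrinsic volumes are
$$\mu_k(P)=\sum_{\dim F=k}\gamma(F,P)\operatorname{vol}_k(F),$$
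where $\gamma(F,P)$ is the normalized external angle at the face $F$. These are the coefficients of the Steiner formula. They are continuous, locally bounded, invariant valuations that do not depend on the ambient dimension.

**Theorem B.** *Let $\varphi$ be a real valuation on the polytopes of $X^n$, invariant under orientation-preserving isometries. Each of the following conditions implies that $\varphi$ is a linear combination of $\mu_0,\dots,\mu_n$.*

1. *$\varphi$ is bounded on the polytopes contained in some ball.*
2. *$X^n$ is $\mathbb R^n$ or $\mathbb S^n$, and $\varphi$ is bounded below on the polytopes contained in some ball. This includes all nonnegative $\varphi$.*
3. *$\varphi$ is Borel measurable.*

Parts 1 and 2 answer the two questions of McMullen and Schneider. Part 3 is a by-product that extends [K1] to the curved spaces. Since monotone valuations are locally bounded, Theorem B contains the continuous, monotone and measurable classifications on polytopes.

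Parts 1 and 2 are false for general convex bodies, as affine surface area shows. We do not decide whether a one-sided bound suffices in $\mathbb H^n$.

The proofs in [K1, WW, L1, L2] average the valuation, which requires measurability. Our main step is an automatic continuity theorem. We assemble $N$ congruent copies of a thin polytope, together with pieces that are negligible by induction, into a single *convex* polytope. Boundedness then forces the value of the thin polytope to be $O(1/N)$.

## 2. Signed decompositions

A valuation is *simple* if it vanishes on lower-dimensional sets. Write $[P]$ for the indicator function of $P$, and $\doteq$ for equality off finitely many hyperplanes. A simple valuation respects every relation $\sum\pm[P_i]\doteq0$, as one sees by cutting along all the hyperplanes involved. Write $\equiv$ for $\doteq$ modulo indicators of polyhedra that contain a line.

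We use four standard identities.

**Orthoschemes** (Schläfli; see [L2]). Let $P$ be an $n$-polytope and $x$ a point. On the sphere, assume that both lie in a small ball. For a complete flag of faces $\mathcal F=(F_0\subset\dots\subset F_n=P)$, let $p_i$ be the foot of the perpendicular from $x$ to $\operatorname{aff}F_i$, and put $O_{\mathcal F}(x)=\operatorname{conv}(p_0,\dots,p_n)$.

Let $\sigma_i$ be $1$, $0$ or $-1$ according as $p_i$ lies on the same side of $\operatorname{aff}F_{i-1}$ as $F_i$, on it, or on the other side. Put $\sigma_{\mathcal F}(x)=\sigma_1\cdots\sigma_n$. Iterating the signed decomposition into pyramids over facets gives
$$[P]\doteq\sum_{\mathcal F}\sigma_{\mathcal F}(x)\,[O_{\mathcal F}(x)].\tag{1}$$

**Brianchon–Gram.** If a polytope $P$ has tangent cones $v+T_v$ at its vertices, then
$$[P]\equiv\sum_v[v+T_v].\tag{2}$$

**Signed stellar subdivision** (see [L2]). For a full-dimensional simplicial cone $C$ and $x\ne0$,
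$$[C]\equiv\sum_{F\text{ facet}}\sigma_F(x)\,[F+\mathbb R_{\ge0}x].\tag{3}$$
Here $\sigma_F(x)$ is the sign of the inner product of $x$ with the inner normal of $F$.

**The Moreau fan** (see [BMS, §3.1]). For a cone $C\subseteq\mathbb R^n$ with normal cones $N_FC$,
$$[\mathbb R^n]\doteq\sum_{F\text{ face}}[F+N_FC].\tag{4}$$

The next lemma is the classical incentre argument from scissors congruence.

**Lemma 1.** *A simple valuation on the polytopes of $X^n$ that is invariant under orientation-preserving isometries is invariant under all isometries.*

*Proof.* This is clear for $n=1$, so let $n\ge2$. For a reflection $r$, the simple valuation $\varphi^-(P)=\varphi(P)-\varphi(rP)$ changes sign under every reflection. Apply (1) to a small simplex, with $x$ its incentre. Two flags that differ only in $F_{n-1}$ have the same sign. Their orthoschemes are mirror images in the hyperplane through $x$ and $F_{n-2}$. So $\varphi^-$ vanishes on small simplices, hence on all polytopes. ∎

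## 3. Almost orthogonal products have small value

In this section $B$ is an open ball centred at $0\in\mathbb R^n$. We fix a simple $O(n)$-invariant valuation $\psi$ on the polytopes in $B$, with $|\psi|\le\beta$. Translation invariance is not assumed.

### 3.1. Extension to polyhedra

For an $n$-dimensional convex polyhedron $P$, define
$$\psi(P)=\sum_{\mathcal F:\ F_0\in B}\sigma_{\mathcal F}(0)\,\psi(O_{\mathcal F}(0)).$$
Give lower-dimensional polyhedra the value $0$. The orthoschemes in the sum lie in $B$. By (1), the definition agrees with the old one for polytopes in $B$.

The extension respects $\doteq$. To see this, fix a flag of affine subspaces for which the feet $p_0,\dots,p_n$ of the origin are distinct. Its coefficient in the sum is $\sigma_{\mathcal F}(0)$ if it is spanned by a flag $\mathcal F$ of $P$, and $0$ otherwise. For small $t>0$, this coefficient equals
$$\sum_{s\in\{\pm1\}^n}s_1\cdots s_n\,[P]\Big(p_0+\sum_i s_it^i(p_i-p_{i-1})\Big).$$
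Indeed, summing over $s_n$ leaves the signed indicator of the facet in the given hyperplane, if there is one, and we can iterate. The displayed expression is linear in $[P]$. For small $t$, its evaluation points avoid any given finite set of hyperplanes.

The extension is $O(n)$-invariant, and it is bounded on polyhedra with a bounded number of facets. It vanishes on polyhedra containing a line, so it respects $\equiv$. Finally,
$$\psi(R+C)=0\quad\text{if $C$ is a cone in a subspace $V\neq0$ and $R\subset V^\perp$ is a polytope.}\tag{5}$$
This holds because some step of each flag enlarges only the face of $C$, and that step does not move the foot of the origin.

### 3.2. The key proposition

Call a sequence of polytopes *tame* if the numbers of vertices are bounded and the polytopes eventually lie in a fixed compact subset of $B$.

**Proposition 2.** *Let $C$ be a simplicial cone of dimension $j\ge1$. Let $(R_m)$ be a tame sequence in $(\operatorname{lin}C)^\perp$, and let $A_m\to I$ in $GL(n)$. Then*
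$$\psi\big(A_m(R_m+C)\big)\to0 .$$

For orthogonal subspaces $W,V$, a polytope $R\subset W$, a linear map $M:W\to V$ and a cone $D\subseteq V$, write
$$P(R,M,D)=\{z+Mz+w:\ z\in R,\ w\in D\}.$$

**Lemma 3.** *Let $D$ be a simplicial cone spanning $V$, and let $\delta=\max_{z\in R}|Mz|$. In $W\oplus V$ we have*
$$[P(R,M,D)]\doteq[R+D]+\sum_\alpha\pm[R_\alpha+F_\alpha].$$
*Here each $F_\alpha$ is a proper face of $D$. Each $R_\alpha$ is a polytope orthogonal to $F_\alpha$ and lies within distance $\kappa\delta$ of $R$, where $\kappa$ depends only on $D$. The numbers of terms and of their vertices are bounded in terms of $n$ and the number of vertices of $R$.*

*Proof.* Induct on $\dim D$; dimension $0$ is trivial. Let $\xi_i$ be the coordinates with respect to the generators $e_i$ of $D$. Cut $R$ so that each $\xi_i(Mz)$ has constant sign. Then
$$[\xi_i\ge\xi_i(Mz)]\doteq[\xi_i\ge0]\pm[\xi_i\text{ lies between $0$ and }\xi_i(Mz)].$$
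Multiplying these identities gives $[R+D]$ and terms $\pm[S+F]$. In such a term, $F=\operatorname{cone}(e_i:i\notin J)$ with $J\neq\emptyset$, and $S$ is a polytope in $W+\operatorname{lin}(e_i:i\in J)$ within $O(\delta)$ of $R$.

This subspace is the graph of a linear map $M'$ from $(W\oplus V)\cap F^\perp$ to $\operatorname{lin}F$. The map vanishes on $W$, and its norm depends only on $D$. Hence $S+F=P(R',M',F)$, where $R'$ is within $O(\delta)$ of $R$ and $\max_{R'}|M'z|=O(\delta)$. Apply the induction hypothesis. ∎

*Proof of Proposition 2.* We induct on $j$. The case $j=n$ is (5), so let $j<n$. Put $V=\operatorname{lin}C$ and $W=V^\perp$.

We usually suppress the index $m$. Throughout, $R$ is tame, $M\to0$, and $L\to I$ in $GL(V)$. We may pass to subsequences, so sums with boundedly many terms can be treated term by term. A simplicial cone *splits* if it is an orthogonal sum of two cones of positive dimension.

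Composing $A_m$ with rotations that tend to $I$, we may assume $A_mV=V$. The polyhedra in the proposition then have the form $P(R,M,LC)$.

**Step 1. If $D$ spans $V$ and splits, then $\psi(P(R,M,LD))\to0$.**

Write $D=D_1+D_2$, and extend $L$ by the identity on $W$. Then
$$P(R,M,LD)=L\,P(R,M_1+M_2,D)$$
with maps $M_i:W\to\operatorname{lin}D_i$ that tend to $0$. Let $S(z+w)=z+M_2z+w$ for $z\in W$ and $w\in V$. Our polyhedron is $LS\big(P(R,M_1,D_1)+D_2\big)$.

Apply Lemma 3 to $P(R,M_1,D_1)$. The error terms are $LS(R_\alpha+F_\alpha+D_2)$, where $R_\alpha$ is tame and orthogonal to $F_\alpha+D_2$. Since $1\le\dim(F_\alpha+D_2)<j$, their values tend to $0$ by induction.

So we may replace $M_1$ by $0$, and then likewise $M_2$. What remains is $R+LD$, which has value $0$ by (5). In particular, the proposition holds for all split cones of dimension $j$.

**Step 2. If $D$ is simplicial and spans $V$, then $\psi(P(R,M,LD))-\psi(P(R,M,D))\to0$.**

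Let $e_1,\dots,e_j$ generate $D$, and let $e_i^*$ be the dual basis. The Moreau fan of $D$ in $V$ consists of the cones
$$D_J=\operatorname{cone}(e_i:i\in J)+\operatorname{cone}(-e_i^*:i\notin J).$$
It is a complete simplicial fan. It remains one when each $e_i$ is replaced by the nearby vector $Le_i$ and the $e_i^*$ are kept. Call the new cones $D_J'$. Subtracting the two decompositions of $V$ gives
$$[LD]-[D]\doteq\sum_{0<|J|<j}\big([D_J]-[D_J']\big).$$
Each $D_J$ in this sum splits, so Step 1 applies to every term.

**Step 3. Let $a\in V$ be a unit vector and $s$ the reflection in $a^\perp$. For every simplicial cone $D$ spanning $V$,**
$$\Delta:=\psi(P(R,M,D))-\psi(P(R,sM,D))\to0 .$$

*Reducing $D$.* Apply (3) with apex $a$. Apply it again in each facet, with the projection of $a$ as apex, and continue downwards. If a projection is zero, the cone reached at that point splits and is covered by Step 1. We may therefore assume
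$$D=\Big\{\sum_i y_ib_iu_i:\ y_1\ge\dots\ge y_j\ge0\Big\},\qquad a=\sum_i b_iu_i.\tag{6}$$
Here $(u_i)$ is an orthonormal basis of $V$ and all $b_i>0$. These data do not depend on $m$.

*Reducing $R$.* Write $Mz=M_0z-\ell(z)a$ with $M_0z\perp a$, so that $sMz=M_0z+\ell(z)a$. Transfer $R$ and $\ell$ to the graph $W_0$ of $M_0$. Note that $W_0\perp a$.

We may assume $\ell\ne0$. Cutting $R$ along $Z=\ker\ell\subset W_0$, and exchanging $M$ and $sM$ if necessary, we may assume $\ell\ge0$ on $R$. Write $\ell=\varepsilon\langle e,\cdot\rangle$, where $e\in W_0$ is a unit vector and $0<\varepsilon\to0$.

The polytope $R$ is a signed sum of the regions between its facets and their orthogonal projections to $Z$. These regions are tame. So we may assume
$$R=\{z+xe:\ z\in Z_0,\ 0\le x\le h(z)\},\tag{7}$$
where $Z_0\subset Z$ is a polytope and $h$ is affine and nonnegative on $Z_0$.

Put $v_\pm=e\pm\varepsilon a$. For a vector $v$ and a cone $T$, put
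$$\Pi(v,T)=\{z+xv+w:\ z\in Z_0,\ 0\le x\le h(z),\ w\in T\}.$$
Then $\Delta=\psi(\Pi(v_-,D))-\psi(\Pi(v_+,D))$.

*A rotation.* Let $Y=\mathbb Re+V$, so that $\mathbb R^n$ is the direct sum of $Z$ and $Y$. Let $g$ be the rotation in the plane $\operatorname{lin}(e,a)$ that takes $v_-$ to $v_+$. Its angle is $\theta=2\arctan\varepsilon$. It fixes $Z$ pointwise and preserves $Y$.

Use coordinates $(x,y_1,\dots,y_j)$ on $Y$ defined by
$$p=xv_-+2\varepsilon\sum_i y_ib_iu_i .$$
Then $v_-=(1,0)$ and $v_+=(1,\mathbf 1)$. The vector $(g-I)(\varepsilon u_i)$ has norm $O(\varepsilon^2)$, so its coordinates are $O(\varepsilon)$. Thus the matrix of $g|_Y$ tends to that of $(x,y)\mapsto(x,y+x\mathbf 1)$.

All the $y_i$ agree on $\operatorname{lin}(e,a)$. Hence there are linear forms $t_k$, independent of $i$, with
$$y_i\circ g^{-k}=y_i-t_k,\qquad t_0=0,\qquad t_k\to kx\ \text{ coefficientwise}.$$
On the same plane we have $x=\langle e,\cdot\rangle$. Therefore, for $p\in Y$,
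$$x(p)-x(gp)=\langle e-g^{-1}e,p\rangle=\sin\theta\,\langle a+\varepsilon e,p\rangle=\sum_i c_iy_i(p),$$
where $c_i=2\varepsilon b_i\sin\theta\,(b_i+\varepsilon\langle e,u_i\rangle)$. These numbers are $O(\varepsilon^2)$, and they are **positive** for large $m$. Composing with $g^{-k}$ gives
$$x\circ g^{-k}-x\circ g^{-(k-1)}=\sum_i c_i(y_i-t_k).\tag{8}$$

*A convex polytope.* Fix an integer $N\geq1$ and define
$$K=\{p\in Y:\ t_N\ge y_1\ge\dots\ge y_j\ge0\},$$
$$f=x+\sum_{k=1}^{N-1}\sum_{i=1}^jc_i\max(y_i-t_k,0),$$
$$Q=\{z+p:\ z\in Z_0,\ p\in K,\ f(p)\le h(z)\}.$$
Since $c_i>0$, the function $f$ is convex, and so is $Q$.

In our coordinates, $K$ tends to the simplicial cone $\{Nx\ge y_1\ge\dots\ge y_j\ge0\}$. So for large $m$, on $K\setminus\{0\}$ we have $f\ge x>0$, $y=O(x)$ and $t_0<\dots<t_N$. It follows that $Q$ is a polytope within $O(\varepsilon)$ of $R$. In particular, $Q\subset B$ for large $m$.

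*Dissecting $Q$.* The following is a curved version of Hadwiger's canonical dissection of a dilated simplex [H]. For integers $N-1\ge k_1\ge\dots\ge k_j\ge0$, let
$$K_{\mathbf k}=\{p\in K:\ t_{k_i}\le y_i\le t_{k_i+1}\text{ for all }i\}.$$
These cones dissect $K$. Let $Q_{\mathbf k}$ be the corresponding pieces of $Q$. On $K_{\mathbf k}$, the function $f$ equals a linear form $f_{\mathbf k}$ whose coefficients differ from those of $x$ by $O(\varepsilon^2)$.

Each maximal block $k_i=\dots=k_{i'}=l$ gives a chain of inequalities
$$t_{l+1}\ge y_i\ge\dots\ge y_{i'}\ge t_l .$$
In the limit, these are the facet inequalities of the cone over a product of simplices, with one factor for each block. This product is a simple polytope. So for large $m$, the chains define a nearby cone of the same combinatorial type. On that cone we have $t_0\le\dots\le t_N$, so it equals $K_{\mathbf k}$.

Apply (2) to the section $K_{\mathbf k}\cap\{f_{\mathbf k}=1\}$, with vertices $v$ and vertex cones $T_v$. This gives
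$$\psi(Q_{\mathbf k})=\sum_v\psi(\Pi(v,T_v)).\tag{9}$$
Each vertex satisfies $v=e+O(\varepsilon)$. An edge vector of the section has $x$-coordinate $O(\varepsilon^2)$, and its $y$-coordinates tend to an edge vector $\eta$ of the product of simplices. After division by $2\varepsilon$, it therefore tends in $\mathbb R^n$ to $\sum_i\eta_ib_iu_i$.

Hence $\Pi(v,T_v)=A'(R'+T)$, where $A'\to I$, the polytope $R'$ is the projection of $R$ to $W$, and $T\subset V$ is a fixed simplicial cone. If $\mathbf k$ has at least two blocks, then $T$ splits, because different blocks involve different $u_i$. In that case $\psi(Q_{\mathbf k})\to0$ by Step 1.

There remain the $N$ constant sequences $\mathbf k=(l,\dots,l)$. For these, $K_{\mathbf k}=g^lK_{\mathbf 0}$, and (8) gives $f_{\mathbf k}=x\circ g^{-l}$. Thus $Q_{\mathbf k}=g^lQ_{\mathbf 0}$ exactly, and
$$\psi(Q)=N\psi(Q_{\mathbf 0})+o(1).$$

We evaluate $\psi(Q_{\mathbf 0})$ by (9). Here $f_{\mathbf 0}=x$, so all $T_v$ lie in $V$. The limiting simplex is $\{1\ge y_1\ge\dots\ge y_j\ge0\}$, and its vertex cones split except at $0$ and $\mathbf 1$. The corresponding two vertices of the section are exactly $v_-$ and $v_+$.

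The cone at $v_-$ is $D$. The cone at $v_+$ tends to $D'=\{0\ge y_1\ge\dots\ge y_j\}$, and Step 2 lets us replace it by $D'$. The cone $\{y_1\ge\dots\ge y_j\}\subseteq V$ contains a line. It is dissected into $D$, $D'$ and the split cones
$$\{y_1\ge\dots\ge y_i\ge0\ge y_{i+1}\ge\dots\ge y_j\},\qquad 0<i<j.$$
So $\psi(\Pi(v_+,D'))=-\psi(\Pi(v_+,D))+o(1)$. Altogether,
$$\psi(Q)=N\Delta+o(1).\tag{10}$$
Since $|\psi(Q)|\le\beta$, we get $\limsup|\Delta|\le\beta/N$. As $N$ is arbitrary, Step 3 follows.

**Step 4. Conclusion.**

By Step 2 it suffices to prove $\psi(P(R_m,M_m,C))\to0$. Suppose this fails, and pass to a subsequence that is bounded away from $0$. Fix a free ultrafilter $\mathcal U$ on the indices. For polyhedral cones $D\subseteq V$, set
$$\lambda_m(D)=\psi(P(R_m,M_m,D)),\qquad\lambda(D)=\lim_{\mathcal U}\lambda_m(D).$$
Then $\lambda$ respects $\equiv$ and is bounded on simplicial cones. It is invariant under the reflections of $V$, by Step 3 and the identity $P(R,M,sD)=sP(R,sM,D)$.

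It is also continuous on simplicial cones spanning $V$, as a function of their generators. Otherwise there would be $D_k\to D$ and $\delta>0$ with $|\lambda(D_k)-\lambda(D)|>\delta$. We could then choose $m_1<m_2<\cdots$ with $|\lambda_{m_k}(D_k)-\lambda_{m_k}(D)|>\delta$, contradicting Step 2.

We can now apply to $\lambda$ the apex averaging of [WW, L1]. By (3),
$$\lambda(C)=\sum_F\sigma_F(x)\,\lambda(F+\mathbb R_{\ge0}x).$$
Each summand is bounded and measurable in $x$, and is odd under the reflection in $\operatorname{lin}F$. Integrating over the unit sphere of $V$ gives $\lambda(C)=0$, a contradiction. ∎

**Corollary 4.** *Consider a tame sequence of orthoschemes with vertices*
$$0,\quad b_1u_1,\quad b_1u_1+b_2u_2,\quad\dots,\quad b_1u_1+\dots+b_nu_n,$$
*where $(u_i)$ is orthonormal and $b_i>0$. Fix $1\le k<n$. If the mutual ratios of $b_{k+1},\dots,b_n$ stay bounded and $b_n/b_k\to0$, then the values of $\psi$ on these orthoschemes tend to $0$.*

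*Proof.* We may take $(u_i)$ to be the standard basis. The orthoscheme is
$$\{z+(b_n/b_k)z_kw:\ z\in R,\ w\in S\}.$$
Here $R\subset\mathbb R^k$ is the orthoscheme with steps $b_1,\dots,b_k$, and $S\subset(\mathbb R^k)^\perp$ is the one with steps $b_{k+1}/b_n,\dots,b_n/b_n$. Along a subsequence, $S$ converges to a nondegenerate simplex. Apply (2) to $S$, and Proposition 2 to each resulting term. ∎

## 4. Automatic continuity

In this section $n\ge2$, and $\varphi$ is a simple isometry-invariant valuation on $X^n$ that is bounded on the polytopes in some ball. "Small" means of diameter less than a sufficiently small fixed constant.

Fix $o\in X^n$, and use the Euclidean, gnomonic or Klein chart centred at $o$. In this chart, polytopes are Euclidean polytopes and the stabilizer of $o$ is $O(n)$. Feet of perpendiculars to subspaces through $o$ are the Euclidean ones, and lengths near $o$ are distorted by a bounded factor. So Corollary 4 applies to small orthoschemes in $X^n$, once the vertex $p_0$ is moved to $o$.

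**Proposition 5.** *On small nondegenerate simplices, $\varphi$ is continuous in each vertex.*

*Proof.* Fix a unit tangent vector $a$ at $o$. Let $\tau_t$ be the translation (transvection) by $t$ along the geodesic in direction $a$, and put $x_t=\tau_to$.

Call a basis $E=(e_1,\dots,e_n)$ of unit tangent vectors *generic* if the projections of $a$ to $\operatorname{lin}(e_i:i\in J)$ and $\operatorname{lin}(e_i:i\in J')$ differ whenever $J\subsetneq J'$. Since $n\geq2$, this implies $e_i\ne\pm a$.

For a simplex with vertex $o$ and edge directions $E$ at $o$, put
$$c(E,t)=\sum_{\mathcal F:\ F_0=o}\sigma_{\mathcal F}(x_t)\,\varphi(O_{\mathcal F}(x_t)).$$
This depends only on $E$ and $t$, and it is uniformly bounded for small $t$. Below, $E$ runs through a sequence with generic limit, and $t$ runs through a positive sequence tending to $0$.

*Moving a vertex.* Let $S$ be a small simplex with edge directions $E$ at $o$. Suppose that its shortest edge at $o$ has length $\rho$ with $\rho/t\to\infty$. Let $S'$ arise from $S$ by moving $o$ to $x_t$. We claim that
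$$\varphi(S)-\varphi(S')=c(E,t)+o(1).\tag{11}$$

Since $E$ tends to a basis, the distance from $o$ to the opposite facet hyperplane is at least a constant times $\rho$. Apply (1) to $S$ with $x=x_t$. The flags through the opposite facet contribute $\varphi(S')$. The flags starting at $o$ contribute $c(E,t)$.

Every other flag has $o\in F_k\setminus F_{k-1}$ for some $1\le k<n$. Then $p_k$ is within $t$ of $o$, while $p_{k-1}$ lies in the opposite facet hyperplane. So $d(p_{k-1},p_k)/t\to\infty$. For $i>k$, genericity shows that $d(p_{i-1},p_i)/t$ has a positive finite limit. Corollary 4 now gives (11).

*The corner term tends to zero.* Let $E^\eta$ arise by turning each $e_i$ away from $a$ through the angle $\eta$, within the plane $\operatorname{lin}(a,e_i)$. Take $\eta=\sqrt t$ or $\eta=2\sqrt t$.

Consider the ray from $o$ in direction $e_i$ and the ray from $x_t$ in direction $\tau_te_i^\eta$. They are coplanar, and in the chart the second direction differs from $e_i^\eta$ by $O(t)$. By the law of sines, they meet at a distance of order $\sqrt t$ from $o$.

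Let $S_0,S_1,S_2$ be the simplices spanned by the $n$ meeting points together with $o$, $x_t$, $x_{2t}$, respectively. Apply (11) to the pairs $(S_0,S_2)$, $(S_0,S_1)$ and $(\tau_{-t}S_1,\tau_{-t}S_2)$. This gives
$$c(E,2t)=c(E,t)+c(E^\eta,t)+o(1).$$
Comparing the two choices of $\eta$ yields $c(E^{\sqrt t},t)=c(E^{2\sqrt t},t)+o(1)$. Applied to the sequence $E^{-\sqrt t}$, this says that $c(E,t)=c(E^{\sqrt t},t)+o(1)$. Hence
$$c(E,2t)=2c(E,t)+o(1).$$
By iteration, $c(E,2^kt)=2^kc(E,t)+o(1)$ for each fixed $k$. Since $c$ is bounded, $c(E,t)\to0$. So the left side of (11) tends to $0$.

*Continuity.* Let $\operatorname{conv}(o,G)$ be a small simplex with facet $G$ opposite $o$, and let $o_m\to o$. Choose $a$ so that the edge directions at $o$ are generic. Choose $t_m\to0$ with $d(o,o_m)/t_m\to0$.

The direction from $o_m$ to $x_{t_m}$ tends to $a$. After isometries tending to the identity, the preceding argument therefore applies to the move from $o_m$ to $x_{t_m}$. It also applies to the move from $o$ to $x_{t_m}$. Thus $\varphi(\operatorname{conv}(o_m,G))\to\varphi(\operatorname{conv}(o,G))$. ∎

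## 5. Proof of Theorem B, parts 1 and 3

The next lemma combines a local form of the averaging in [WW, L1] with van Est's device of differentiating a cocycle.

**Lemma 6.** *Let $\varphi$ be a simple isometry-invariant valuation on $X^n$. Suppose that on small simplices it is bounded, and measurable in each vertex. Then it is a multiple of volume.*

*Proof.* For nearby points, let $\Phi(x_0,\dots,x_n)$ be $\varphi(\operatorname{conv}(x_0,\dots,x_n))$ times the orientation sign. Then $\Phi$ is alternating. The signed pyramid decomposition gives
$$\Phi(x_0,\dots,x_n)=\sum_{i=0}^n\Phi(x_0,\dots,x_{i-1},y,x_{i+1},\dots,x_n).$$

Let $k(x,y)$ be a smooth probability kernel that depends only on $d(x,y)$ and has small support. Integrate the identity against $k(x_0,y)\,dy$. For $i\ge1$, reflect in a hyperplane that contains all $x_l$ with $l\neq i$. This preserves $k(x_0,\cdot)$ and reverses the sign of the $i$-th term. So that term has integral $0$, and
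$$\Phi(x_0,x_1,\dots,x_n)=\int\Phi(y,x_1,\dots,x_n)\,k(x_0,y)\,dy.$$
The same holds in each variable. Near the diagonal, $\Phi$ is therefore uniformly Lipschitz in each variable, and so jointly continuous. Applying the formula in all variables shows that it is smooth there.

In a chart, $\Phi(x,x+h_1,\dots,x+h_n)$ vanishes whenever some $h_i=0$. It therefore equals
$$\omega_x(h_1,\dots,h_n)+O(\max_i|h_i|^{n+1}),$$
where $\omega$ is the mixed derivative in $x_1,\dots,x_n$ on the diagonal. This is an $n$-form invariant under orientation-preserving isometries, so it is a constant multiple of the volume form.

Subtracting a multiple of volume from $\varphi$, we may assume $\omega=0$. A small simplex can be cut into $N^n$ simplices of diameter $O(1/N)$. Its value is thus $O(1/N)$ for every $N$, hence zero. ∎

We now prove parts 1 and 3 by induction on $n$. For $n=1$, subtract the common value of points. What remains is an additive function of length, which is linear under either hypothesis.

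Let $n\ge2$. By induction, the restriction of $\varphi$ to a hyperplane is a linear combination of $\mu_0,\dots,\mu_{n-1}$. Subtracting this combination, we may assume that $\varphi$ is simple. By Lemma 1 it is invariant under all isometries. Part 1 now follows from Proposition 5 and Lemma 6.

For part 3, Lemma 6 shows that we only need boundedness on small simplices. Fix a small $r>0$ and a complete flag of subspaces starting at $o$. Let $H(y)$ be the value of $\varphi$ on the orthoscheme formed by the feet of $y$ on this flag. Since $H$ is measurable, there is $\beta$ with
$$\operatorname{vol}\{y\in B(o,2r):|H(y)|>\beta\}<\frac{\operatorname{vol}B(o,r)}{(n+1)!}.$$
Let $S\subset B(o,r)$ be a simplex and let $x\in B(o,r)$. By (1), $|\varphi(S)|\le\sum_{\mathcal F}|H(g_{\mathcal F}x)|$, where the $g_{\mathcal F}$ are $(n+1)!$ isometries that map $B(o,r)$ into $B(o,2r)$. For some $x$, all terms are at most $\beta$. Hence $|\varphi(S)|\le(n+1)!\,\beta$. ∎

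## 6. Proof of Theorem A

Replacing $\varphi$ by $-\varphi$ if necessary, assume that it is bounded below. We induct on $d$, starting with $O(1)$-invariant valuations in dimension $1$. These equal $\varphi(\{0\})v_0+\varphi(\mathbb R)v_1$.

Let $d\geq2$. The restriction of $\varphi$ to a hyperplane is $O(d-1)$-invariant. By induction, we may subtract a linear combination of the bounded valuations $v_k$ so that $\varphi$ is simple and $\varphi(\mathbb R^d)=0$. By Lemma 1, $\varphi$ is then $O(d)$-invariant.

Let $\mathbb R^d=V_1\oplus V_2$ be an orthogonal decomposition with $d_i=\dim V_i>0$, and let $C_i\subseteq V_i$ be cones. In each argument, $\varphi(C_1+C_2)$ is a simple $O(V_i)$-invariant valuation that is bounded below. By induction,
$$\varphi(C_1+C_2)=v_{d_1}(C_1)\,v_{d_2}(C_2)\,\varphi(\mathbb R^d)=0.$$

For a full-dimensional pointed cone $C$ with polar $C^\circ$, identity (4) now reduces to
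$$\varphi(C)+\varphi(C^\circ)=0.$$
So the lower bound gives an upper bound as well. By part 1 of Theorem B on $\mathbb S^{d-1}$, the simple valuation $\varphi$ is a multiple of $v_d$ on pointed cones. By subdivision, the same holds on all cones. Since $\varphi(\mathbb R^d)=0$, it vanishes.

Finally, by [BMS, §2 and Proposition 2.1], every fan valuation has the form $\mathcal N\mapsto\sum_{C\in\mathcal N}\varphi(\{C\})$, where $C\mapsto\varphi(\{C\})$ is a cone valuation. This gives $(*)$ for all fans. The converse holds because $0\le v_k(C)\le1$. ∎

## 7. Proof of Theorem B, part 2

We induct on $n$. The case $n=1$ holds because an additive function that is bounded below on an interval is linear. For $n\geq 2$ we may assume, as before, that $\varphi$ is simple and isometry-invariant.

On $\mathbb S^n$, extend $\varphi$ to all polyhedral cones by subdivision. Cutting along a fixed fine triangulation shows that the extension is bounded below. Theorem A then applies.

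Now let $X^n=\mathbb R^n$. By subdivision, $\varphi$ is bounded below on the polytopes in any given bounded set. It is also bounded above on the simplices in such a set, because the complement of a simplex in a cube can be cut into $n+1$ polytopes.

Subtract a multiple of volume so that the unit cube has value $0$. As in Section 6, induction shows that $\varphi$ vanishes on all orthogonal products of polytopes of positive dimension. We must show that $\varphi=0$.

For $n=2$, this holds because every polygon is scissors congruent to a rectangle.

### The case $n\ge4$

Sections 3 and 4 and Lemma 6 use the upper bound only for simplices, except in the conclusion drawn from (10). With only a lower bound, (10) gives
$$\liminf\Delta\ge0\tag{12}$$
for all $D$ as in (6) and all $R$ as in (7). It suffices to deduce $\Delta\to0$ from this.

Suppose $j\ge2$. Permuting the pairs $(b_i,u_i)$ gives $j!$ cones of the form (6), all with the same $a$. They dissect an orthant, which splits. By Step 1, the sum of the corresponding quantities $\Delta$ tends to $0$. By (12), each of them tends to $0$.

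Suppose $j=1$. Then $\Delta$ is the value of $\varphi$ on the wedge
$$\{z+xe+wa:\ z\in Z_0,\ 0\le x\le h(z),\ |w|\le\varepsilon x\}.$$
The polytope $Q$ consists of exactly $N$ copies of this wedge. So (12) holds for such wedges in any fixed ball.

Since $\dim Z=n-2\ge2$, the function $h$ is constant along some unit vector $u\in Z$. Let $Z_1\supseteq Z_0$ be the product of the projection of $Z_0$ to $u^\perp$ with an interval of bounded length in $\mathbb Ru$. The wedge over $Z_1$ is an orthogonal product, so it has value $0$.

Dissect $Z_1$ into $Z_0$ and boundedly many other polytopes, each with boundedly many vertices. The wedges over all these pieces satisfy (12), and their values sum to $0$. Hence $\Delta\to0$.

Proposition 5 and Lemma 6 now apply, and $\varphi=0$.

### The case $n=3$

We use Sydler's theorem [Sy]: volume and the Dehn invariant $\sum_e\ell_e\otimes\theta_e\in\mathbb R\otimes_{\mathbb Z}\mathbb R/\pi\mathbb Z$ determine scissors congruence in $\mathbb R^3$. The functional equations below are modelled on Jessen's proof of that theorem [J].

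For an orthoscheme $T$, the simplex $(s+t)T$ is dissected into translates of $sT$ and $tT$ and two orthogonal products. So $t\mapsto\varphi(tT)$ is additive and locally bounded, hence linear. By (1), $\varphi(tP)=t\varphi(P)$ for all polytopes $P$ and all $t>0$.

Since $\varphi$ vanishes on boxes, Sydler's theorem shows that it is an additive function of the Dehn invariant. By homogeneity, this function is $\mathbb R$-linear. Extending it linearly to the whole tensor product gives
$$\varphi(P)=\sum_e\ell_e\,q(\theta_e),$$
where $q:\mathbb R\to\mathbb R$ is additive and $q(\pi)=0$.

Define $h$ on $(0,1)$ by $h(\sin\alpha)=q(\alpha)\cot\alpha$ for $0<\alpha<\pi/2$. Every orthoscheme is similar to one with steps $\cot\alpha$, $\cot\alpha\cot\alpha'$, $\cot\alpha'$. Put $\sin\omega=\sin\alpha\sin\alpha'$. The non-right dihedral angles of this orthoscheme are $\alpha$, $\alpha'$ and $\pi/2-\omega$, at edges of lengths $\cot\alpha$, $\cot\alpha'$ and $\cot\omega$. Its value is therefore
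$$h(x)+h(y)-h(xy),\qquad x=\sin\alpha,\quad y=\sin\alpha'.\tag{13}$$
Since $\varphi$ is locally bounded on simplices, (13) is locally bounded on $(0,1)^2$.

We need the following fact. *If $u(x+y)-u(x)-u(y)$ is locally bounded on $(0,\infty)^2$, then $u$ is the sum of an additive function and a locally bounded function.*

To prove it, define $u_1(x)=u(x-\lfloor x\rfloor+1)+(\lfloor x\rfloor-1)u(1)$ on $\mathbb R$. Then $u-u_1$ is locally bounded on $(0,\infty)$. The expression $u_1(x+y)-u_1(x)-u_1(y)$ is $\mathbb Z^2$-periodic and bounded on $[1,2]^2$, so it is bounded. By Hyers' theorem [Hy], $u_1$ is within a bounded distance of an additive function. This proves the fact.

Apply the fact to $t\mapsto h(e^{-t})$. We obtain a function $L$ on $(0,\infty)$ with $L(xy)=L(x)+L(y)$ such that $h-L$ is locally bounded on $(0,1)$. Put $D(x)=xL(x)$. The relation $q(\alpha)+q(\pi/2-\alpha)=0$ reads
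$$\sin^2\!\alpha\;h(\sin\alpha)+\cos^2\!\alpha\;h(\cos\alpha)=0.$$
So $D(u)+D(1-u)$ is locally bounded on $(0,1)$. Moreover,
$$D(x)+D(y)-D(x+y)=(x+y)\big(D(u)+D(1-u)\big),\qquad u=\frac{x}{x+y}.$$
By the fact again, $D-A$ is locally bounded for some additive function $A$.

Since $D(xy)=xD(y)+yD(x)$, the biadditive function $A(xy)-xA(y)-yA(x)$ is locally bounded on $(0,\infty)^2$. It therefore equals $cxy$ for a constant $c$. Then $\partial x=A(x)+cx$ is a derivation of $\mathbb R$, and $h(x)-\partial x/x$ is locally bounded on $(0,1)$.

By the addition formulas, the function
$$q_0(\alpha)=\cos\alpha\,\partial(\sin\alpha)-\sin\alpha\,\partial(\cos\alpha)$$
is additive. It vanishes at $\pi$, and on $(0,\pi/2)$ it equals $\partial(\sin\alpha)/\cos\alpha$. So $q-q_0$ is additive, locally bounded on $(0,\pi/2)$, and zero at $\pi$. Thus $q=q_0$, which means $h(x)=\partial x/x$.

Expression (13) now vanishes identically. So $\varphi$ vanishes on all orthoschemes, and by (1) on all polytopes. ∎
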